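# Stationary flows of a viscous gas past an obstacle for all heat ratios $\gamma\ge 1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct large weak solutions of the stationary compressible Navier–Stokes equations outside an arbitrary smooth body in $\mathbb R^3$. The pressure is $\rho^\gamma$ with any $\gamma\ge1$, and no symmetry is assumed. The density at infinity and the drag are prescribed freely, and the velocity at infinity is found with the solution. That velocity can be prescribed instead if it is zero or if the obstacle is permeable; in the second case all Mach and Reynolds numbers are reached. The main tool is a Harnack-type inequality, which replaces the missing bound on the total mass.

## 1. Introduction and main results

Let $K\subset\mathbb R^3$ be empty or the closure of a bounded smooth open set, and let $\Omega=\mathbb R^3\setminus K$ be connected. The density $\rho\ge0$ and the velocity $u$ of a steady barotropic gas in $\Omega$ satisfy

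$$\begin{cases}\operatorname{div}(\rho u)=0,\\ \operatorname{div}(\rho u\otimes u)-\mu\Delta u-\lambda\nabla\operatorname{div}u+\nabla P=g-\kappa u,\end{cases}\tag{1.1}$$

where

$$P=\rho^\gamma,\qquad \gamma\ge1,\qquad \mu>0,\qquad\lambda\ge0.\tag{1.2}$$

The force $g$ and the coefficient $\kappa\ge0$ are bounded and compactly supported. The term $-\kappa u$ is the Brinkman resistance of a permeable obstacle. We impose

$$u=0\ \text{ on }\partial\Omega,\qquad(\rho,u)\to(\rho_\infty,u_\infty)\ \text{ as }|x|\to\infty,\qquad\rho_\infty>0.\tag{1.3}$$

In bounded and periodic domains, the theory of large weak solutions begins with Lions [13]. The potential estimates of Frehse–Goj–Steinhauer [8], Plotnikov–Sokołowski [18] and Březina–Novotný [2] lowered the admissible values of $\gamma$. Every $\gamma>1$ was reached by Jiang–Zhou [11] on the torus and by Plotnikov–Weigant [19] for no-slip walls. These arguments start from the prescribed total mass.

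Less is known in unbounded domains. For $u_\infty=0$, large solutions are available when $\gamma>3$; see [13, Section 6.8], [15] and [17]. Fan–Jiang [5] treated $\gamma=1$ for axisymmetric flows in $\mathbb R^2\times\mathbb T$, with a force of zero axial mean and with a weighted mass prescribed in place of $\rho_\infty$. For $u_\infty\neq0$, the results we know for the law (1.2) concern small data; see Novotný–Padula [16] and Shibata–Tanaka [22], and also Matsumura–Nishida [14]. Large inflow in bounded domains was handled by Feireisl–Novotný [7] under a hard-sphere pressure law, which bounds the density.

For incompressible fluids, by contrast, large flows past a body are classical. Leray [12] prescribed the velocity at infinity, while Weinberger [23] and Serre [20] prescribed the force on the body. This paper solves the second problem for a gas and a translating body, and the first problem in two cases.

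We fix the notation. Put $S=\mu\nabla u+\lambda(\operatorname{div}u)I$ and $\nu=\mu+\lambda$, with $(\nabla u)_{ij}=\partial_iu_j$ and $(\operatorname{div}G)_j=\partial_iG_{ij}$. The mean of $f$ over $B$ is $\langle f\rangle_B$. Both $\rho$ and $u$ are extended by zero to $K$. A *renormalizing function* is a function $b\in C^1([0,\infty))$ whose derivative has compact support.

**Definition 1.1.** A pair $(\rho\ge0,u)$ is a weak solution of (1.1)–(1.3) if the following hold.

i) $\rho^\gamma,\rho u\in L^1_{loc}(\mathbb R^3)$, $\rho|u|^2\in L^1_{loc}(\Omega)$ and $\nabla u\in L^2(\mathbb R^3)$.

ii) The momentum equation holds in $\mathcal D'(\Omega)$. In $\mathcal D'(\mathbb R^3)$ we have $\operatorname{div}(\rho u)=0$ and, for every renormalizing function $b$,
$$\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0.\tag{1.4}$$

iii) $u-u_\infty\in L^6(\mathbb R^3)$, and $\int_{B_1(x)}|\rho^\gamma-\rho_\infty^\gamma|\to0$ as $|x|\to\infty$.

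When $g=\kappa=0$, the *drag*, that is, the force exerted by the gas on $K$, is

$$\mathcal F_j=\int_\Omega(\rho u_iu_j+P\delta_{ij}-S_{ij})\,\partial_i\chi\,dx,\tag{1.5}$$

where $\chi\in C_c^\infty(\mathbb R^3)$ equals $1$ near $K$. It does not depend on $\chi$, and it is unchanged if $S$ is replaced by the symmetric Newtonian stress.

We approximate $\Omega$ by $\Omega_\ell=\mathbb T_\ell\setminus K$, where $\mathbb T_\ell=\mathbb R^3/\ell\mathbb Z^3$ and $\ell$ is large. With $P_\ell(\rho)=\rho^\gamma+\ell^{-1}\rho^\alpha$, $\alpha=\gamma+10$ and $\bar u=\langle u\rangle_{\mathbb T_\ell}$, consider

$$\begin{cases}\operatorname{div}(\rho u)=0,\qquad\langle\rho\rangle_{\Omega_\ell}=\rho_\infty,\qquad u|_{\partial\Omega_\ell}=0,\\ \operatorname{div}(\rho u\otimes u)-\operatorname{div}S+\nabla P_\ell(\rho)=g-\kappa u+f_\ell,\\ f_\ell=\ell^{-3}\big(F+m(W-\bar u)\big).\end{cases}\tag{1.6}$$

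The vectors $F,W$ and the number $m$ are chosen in one of two ways.

- **Case I.** $K\ne\emptyset$, $g=\kappa=0$, $F$ is given, $W=0$ and $m=0$.
- **Case II.** $W$ is given, either $W=0$ or $K=\emptyset$, $F=0$ and $m=\ell$.

**Lemma 1.1.** *In both cases (1.6) has a solution with $0\le\rho\in L^{2\alpha}$ and $u\in H^1(\mathbb T_\ell)$. The continuity equation and (1.4) hold on $\mathbb T_\ell$. Moreover*

$$\int S:\nabla u+m|\bar u-W|^2\le F\cdot\bar u+\int(g-\kappa u)\cdot(u-W),\tag{1.7}$$

*and, with $C$ independent of $\ell$,*

$$\|\nabla u\|_{L^2}+\|u-\bar u\|_{L^6}+|\bar u|+\ell^{5/2}|f_\ell|\le C.\tag{1.8}$$

The bound (1.8) says nothing about the density near the body. Our first result supplies this information. We call $(\rho,u,p,\Sigma)$ *admissible* in an open set $\mathcal O$ if

$$0\le\rho\le p,\qquad u\in H^1(\mathcal O),\qquad\Sigma\in L^2(\mathcal O),\qquad e:=p+\rho|u|^2\in L^1(\mathcal O),$$

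and

$$\operatorname{div}(\rho u)=0,\qquad\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\Sigma\qquad\text{in }\mathcal D'(\mathcal O).\tag{1.9}$$

No pressure law and no boundary condition is assumed here. In the applications $p$ is the pressure plus $1$.

**Lemma 1.2 (Harnack-type inequality).** *Let $\mathcal O\subset\mathbb R^3$ be a bounded smooth domain, $B\subset\mathcal O$ a ball, $d=\operatorname{dist}(\cdot,\partial\mathcal O)$ and $\sigma=13/25$. Every admissible quadruple with $\|u\|_{H^1(\mathcal O)}\le N$ satisfies*

$$\int_{\mathcal O}\big(p+\rho|u|+d^\sigma\rho|u|^2\big)\le C(\mathcal O,B,N)\Big(\int_Be+\|\Sigma\|_{L^2(\mathcal O)}\Big).\tag{1.10}$$

It leads to the two existence theorems.

**Theorem 1.1 (prescribed drag).** *Assume (1.2), $K\neq\emptyset$ and $g=\kappa=0$. For every $\rho_\infty>0$ and every $F\in\mathbb R^3$ there are a vector $u_\infty$ and a weak solution of (1.1)–(1.3) with drag $\mathcal F=F$ and*

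$$\int_\Omega\big(\mu|\nabla u|^2+\lambda(\operatorname{div}u)^2\big)\le F\cdot u_\infty.\tag{1.11}$$

*If $F\neq0$, then $F\cdot u_\infty>0$; in particular $u_\infty\ne0$.*

**Theorem 1.2 (prescribed far field).** *Assume (1.2), and let $g$ and $\kappa\ge0$ be bounded with compact support. Let $\rho_\infty>0$ and $u_\infty\in\mathbb R^3$ be given, and suppose that $u_\infty=0$ or $K=\emptyset$. Then (1.1)–(1.3) has a weak solution with*

$$\int_\Omega\big(\mu|\nabla u|^2+\lambda(\operatorname{div}u)^2\big)\le\int_\Omega(g-\kappa u)\cdot(u-u_\infty).\tag{1.12}$$

**Remark 1.1.** Theorem 1.1 says that a body of any shape, towed without rotation by any constant force, admits a steady motion through the gas. With $K=\emptyset$, Theorem 1.2 gives subsonic, sonic and supersonic flows past a permeable obstacle at every Reynolds number. With $u_\infty=0$, it lowers the threshold $\gamma>3$ to $\gamma\ge1$ for forces independent of the density. It is then a counterpart of [5, Theorem 1.2] in $\mathbb R^3$ and in exterior domains, without symmetry or cancellation conditions, and with $\rho_\infty$ itself prescribed.

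**Remark 1.2.** Two problems are not solved here. For a rigid body we cannot prescribe both $\rho_\infty$ and a nonzero $u_\infty$, since we have no bound on the drag in terms of the speed. In particular we do not determine which speeds occur in Theorem 1.1. We also do not treat forces of the form $\rho f$, which are allowed in [13] when $\gamma>3$.

Three points in the proof deserve comment.

*1. The missing bound on the mass.* Near a smooth surface, a normal test field controls the pressure and the normal kinetic energy. The remaining danger is a thin tangential jet. A radial test field shows that the energy of such a jet spreads over many small balls, and the $H^1$ bound prevents the velocity from being large in all of them. Hence the energy near a surface is controlled by the energy at a fixed distance from it. Applied to the wall, this excludes boundary concentration. Applied to a family of spheres, it gives Lemma 1.2.

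*2. The far field.* For constant $U$ we have $\operatorname{div}(\rho u\otimes u)=\operatorname{div}(\rho u\otimes(u-U))$. On a ball of large radius $r$, the velocity oscillates by $O(r^{-1/2})$. The relative oscillations of the pressure are therefore summable over dyadic scales. No linearized operator is inverted, so the Mach number plays no role.

*3. Oscillations arriving from infinity.* When $u_\infty\ne0$, oscillations of the density may be carried in from upstream. Viscosity damps them except near vacuum. We show that the nearly vacuous part of $B_R$ has measure $O(R^{9/10})$, which is too small to carry a flux.

Section 2 collects the tools and proves Lemma 1.1. Section 3 contains the a priori estimates, including Lemma 1.2. In Section 4 we let $\ell\to\infty$ and prove both theorems.

## 2. Preparations

We begin with three standard facts. For the first, see for instance [2]; for the second, [1] and [9, Chapter III]; for the third, [4].

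**Lemma 2.1.** *i) Let $\omega\ge0$ be supported in $\overline B_1$, with $\sup_y\int\omega(x)|x-y|^{-1}dx\le A$. Then $\int\omega|v|^2\le CA\|v\|^2_{H^1(B_2)}$ for all $v\in H^1(B_2)$.*

*ii) There is a linear operator $\mathcal T$, bounded on $L^s(B_1)$ for every $1<s<\infty$, with this property: if $p,G\in L^s(B_1)$ and $\nabla p=\operatorname{div}G$, then $p-\langle p\rangle_{B_1}=\mathcal TG$. Also $\|p-\langle p\rangle_{\Omega_\ell}\|_{L^2}\le C_\ell\|\nabla p\|_{H^{-1}(\Omega_\ell)}$.*

*iii) Let $0\le f\in L^2_{loc}$, $u\in H^1_{loc}$ and $\operatorname{div}(fu)=r\in L^1_{loc}$. Then, for every renormalizing function $b$,*
$$\operatorname{div}(b(f)u)+(fb'(f)-b(f))\operatorname{div}u=b'(f)r.$$

Serre [21] tested positive tensors against gradients of solutions of Monge–Ampère equations. Hong–Peng–Zhu [10] capped the Hessian of such a potential, by barycentric transport, so that it can be paired with a viscous stress; they obtained evolutionary solutions for $\gamma>4/3$. The next lemma is a local variant of that idea, with a different construction.

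**Lemma 2.2.** *For every compact $E\subset\overline B_1$ with $|E|>0$ there is a smooth field $V$ on $B_2$, with symmetric gradient, such that*

$$0\le\nabla V\le I,\qquad|V|\le C|E|^{1/3},\qquad\operatorname{div}V\ge\tfrac12\ \text{ on }E.$$

*Proof.* If $|E|$ exceeds a small absolute constant, take $V=x$. Otherwise choose a smooth bounded $f>0$ on $\mathbb R^3$ with $f\ge1$ on $E$ and $\int f\le2|E|$. Consider

$$\det\nabla^2w=f(y+\nabla w)\ \text{ in }B_4,\qquad w=0\ \text{ on }\partial B_4.$$

By Caffarelli–Nirenberg–Spruck [3, Section 7], a Dirichlet problem $\det\nabla^2w=\psi(y,\nabla w)$ in a ball, with $\psi$ smooth and positive, has a smooth strictly convex solution whenever it has a strictly convex subsolution with the same boundary values. Here a large multiple of $|y|^2-16$ is such a subsolution.

The map $X(y)=y+\nabla w(y)$ is injective and its Jacobian is at least $1$. Hence

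$$|\nabla w(B_4)|=\int_{B_4}f\circ X\le\int f\le2|E|.$$

The set $\nabla w(B_4)$ contains the ball of radius $\sup|w|/8$ about the origin, so $\sup|w|\le C|E|^{1/3}$. By convexity, $|\nabla w|\le C|E|^{1/3}\le1$ on $\overline B_3$. Brouwer's theorem, applied to $y\mapsto x-\nabla w(y)$, gives $B_2\subset X(\overline B_3)$.

Put $V=\nabla w\circ X^{-1}$. Then $\nabla V=H(I+H)^{-1}$, where $H=\nabla^2w\circ X^{-1}>0$ and $\det H=f$. On $E$ some eigenvalue of $H$ is at least $1$, so $\operatorname{div}V\ge1/2$. ∎

*Proof of Lemma 1.1.* We adapt the scheme of [13, 17] to the domain $\Omega_\ell$ and the force $f_\ell$.

*Step 1. The regularized problem.* Put $z=u-W$. In both cases $z$ and $u$ vanish on $\partial\Omega_\ell$, which may be empty. For $\varepsilon\in(0,1)$ and $t\in[0,1]$, consider

$$\varepsilon(\rho-\rho_\infty)-\varepsilon\Delta\rho+\operatorname{div}(\rho u)=0,\qquad\partial_n\rho|_{\partial\Omega_\ell}=0,\tag{2.1}$$

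$$-\operatorname{div}S+m\ell^{-3}\bar z=t\Big[-\rho u\cdot\nabla z-\tfrac12\operatorname{div}(\rho u)z-\nabla P_\ell(\rho)+g-\kappa u+\ell^{-3}F\Big].\tag{2.2}$$

Given $z\in W^{1,\infty}$, the Fredholm alternative and the maximum principle give a unique solution $\rho\in W^{2,6}$ of (2.1). It is positive, has mean $\rho_\infty$, and depends continuously on $z$. The left side of (2.2) is coercive, because $K\ne\emptyset$ or $m>0$. Solving for it in $W^{2,6}$ defines a compact map on the fields in $W^{1,\infty}$ that vanish on $\partial\Omega_\ell$.

Test a fixed point with $z$. The convective terms cancel. If $H'(\rho)=P_\ell'(\rho)/\rho$, then (2.1) gives

$$\int\nabla P_\ell(\rho)\cdot z=\varepsilon\int H'(\rho)|\nabla\rho|^2+\varepsilon\int(\rho-\rho_\infty)\big(H(\rho)-H(\rho_\infty)\big)\ge0.$$

So (1.7) holds with its right side multiplied by $t$. Sobolev's inequality $\|u-\bar u\|_{L^6}\le C\|\nabla u\|_{L^2}$ is uniform in $\ell$. In Case I it gives $|\bar u|\le C\|\nabla u\|_{L^2}$, since $u=0$ on $K$. In Case II we use $-\kappa u\cdot(u-W)\le\kappa|W|^2/4$ and obtain $\ell|\bar u-W|^2\le C$. This proves (1.8), uniformly in $\varepsilon$ and $t$.

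For fixed $\varepsilon$, equation (2.1) gives

$$\|\rho\|_{W^{1,4}}\le C(1+\|\rho u\|_{L^4})\le C(1+\|\rho\|_{L^{12}}).$$

Interpolation with the mass bounds $\rho$ in $W^{1,4}$, hence in $L^\infty$ and then in $W^{1,6}$. Equation (2.2) now bounds $z$ successively in $W^{2,3/2}$, $W^{2,5/2}$ and $W^{2,6}$. The Leray–Schauder theorem gives a solution for $t=1$.

*Step 2. The limit $\varepsilon\to0$.* The convective terms equal $\frac12\operatorname{div}(\rho u\otimes z)+\frac12\rho u\cdot\nabla z$, whose $H^{-1}$ norm is at most $C\|\rho\|_{L^6}$. Lemma 2.1 ii) and interpolation with the mass bound $P_\ell(\rho)$ in $L^2$. Testing (2.1) with $\rho$ then bounds $\sqrt\varepsilon\nabla\rho$ in $L^2$. Therefore

$$\operatorname{div}(\rho u)z=\varepsilon\operatorname{div}(\nabla\rho\otimes z)-\varepsilon\nabla\rho\cdot\nabla z-\varepsilon(\rho-\rho_\infty)z\to0\quad\text{in }W^{-1,5/4}.$$

Since $\rho u\cdot\nabla z$ is bounded in $L^{6/5}$, the divergence of (2.2) shows that $P_\ell(\rho)-\nu\operatorname{div}u$ is precompact in $L^{5/4}_{loc}$. Writing bars for weak limits along a subsequence, and $(\rho,u)$ for the limit, we get

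$$\overline{P_\ell\rho}-\overline{P_\ell}\,\rho=\nu\big(\overline{\rho\operatorname{div}u}-\rho\operatorname{div}u\big).$$

Testing (2.1) with $\log\rho$ gives $\int\overline{\rho\operatorname{div}u}\le0$. The limit satisfies $\operatorname{div}(\rho u)=0$ on $\mathbb T_\ell$, with $\rho\in L^2$. So Lemma 2.1 iii) gives (1.4) and, on approximating $\rho\log\rho$, also $\int\rho\operatorname{div}u=0$. Thus $\int(\overline{P_\ell\rho}-\overline{P_\ell}\rho)\le0$. As $P_\ell$ is strictly increasing, the densities converge strongly, and the limit solves (1.6). ∎

## 3. A priori estimates

Admissibility is preserved by dilations of $x$ that leave the values of $\rho,u,p,\Sigma$ unchanged. By mollification, (1.9) may be tested with compactly supported Lipschitz fields. Let $\chi\ge0$ be a cut-off function, and let $\zeta$ be a field with $\nabla\zeta$ symmetric and nonnegative. Testing with $\chi\zeta$ gives

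$$\int\chi(\rho u\otimes u+pI):\nabla\zeta\le\int|\zeta|\big(p|\nabla\chi|+\rho|u||u\cdot\nabla\chi|\big)+\int|\Sigma||\nabla(\chi\zeta)|.\tag{3.1}$$

We often use

$$\zeta_{r,y}(x)=\frac{x-y}{\sqrt{r^2+|x-y|^2}}.$$

It satisfies $|\zeta_{r,y}|\le1$ and $\nabla\zeta_{r,y}\ge0$. Moreover $\nabla\zeta_{r,y}\ge(3r)^{-1}I$ on $B_r(y)$, and both $|\nabla\zeta_{r,y}|$ and $\operatorname{div}\zeta_{r,y}$ are comparable to $(r^2+|x-y|^2)^{-1/2}$.

### 3.1 Estimates in a ball

Fix $\beta=99/100$ and $q=7(1+\beta)/13\in(1,7/6)$. The proof below combines the potential estimates of [8, 18] with the weighted kinetic estimate of [11] and an interpolation like the one in [5].

**Proposition 3.1.** *Let $(\rho,u,p,\Sigma)$ be admissible in $B_2$. Put $A=\|e\|_{L^1(B_2)}+\|\Sigma\|_{L^2(B_2)}$ and $N=\|u\|_{H^1(B_2)}$. Then*

$$\int_{B_1}\rho|v|^2\le CA\|v\|_{H^1(B_2)}^2\quad\text{for all }v\in H^1(B_2),\tag{3.2}$$

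$$\|e\|_{L^q(B_1)}\le C(1+N)^2A,\tag{3.3}$$

$$\int_{B_1}\rho|u|^2\le CA^{106/199}N^{200/199}\Big(\int_{B_1}\rho\Big)^{93/199}.\tag{3.4}$$

*Proof.* Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Use (3.1) with $\zeta=\zeta_{r,y}$. Since $|x-y|^{-1}$ is locally square integrable, we obtain, for all $y$ and $r$,

$$\int_{B_1\cap B_r(y)}e\le CAr,\qquad\int_{B_1}\frac{p}{|x-y|}\,dx\le CA.$$

The second bound, $\rho\le p$ and Lemma 2.1 i) give (3.2). The first bound and Hölder's inequality give

$$\int_{B_1\cap B_r(y)}(\rho|u|^2)^\beta\le CA^\beta r^{3-2\beta}.$$

As $3-2\beta>1$, the Newtonian potential of $(\rho|u|^2)^\beta1_{B_1}$ is at most $CA^\beta$. So Lemma 2.1 i) yields

$$\int_{B_1}\rho^\beta|u|^{2\beta+2}\le CA^\beta N^2.\tag{3.5}$$

Next use (3.1) with the field $V$ of Lemma 2.2. Since $|\nabla V|^2\le\operatorname{div}V$,

$$\int\chi^2|\nabla V|^2\le\int\chi\operatorname{div}V=-\int V\cdot\nabla\chi\le C|E|^{1/3}.$$

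Hence $\int_Ep\le CA|E|^{1/6}$ for all compact $E\subset\overline B_1$. This is a weak $L^{6/5}$ bound, and it implies

$$\|p\|_{L^{7/6}(B_1)}\le CA.\tag{3.6}$$

Finally, write

$$(\rho|u|^2)^q=(\rho^\beta|u|^{2\beta+2})^{7/13}(\rho^{7/6})^{6/13},$$

$$\rho|u|^2=(\rho^\beta|u|^{2\beta+2})^{100/199}(\rho^{7/6})^{6/199}\rho^{93/199}.$$

Hölder's inequality with (3.5) and (3.6) gives (3.3) and (3.4). ∎

### 3.2 Estimates near a wall

This is the central estimate. The normal test field in Step 1 is of the kind used in [19].

**Proposition 3.2.** *Let $\mathcal O$, $d$, $\sigma$ and $N$ be as in Lemma 1.2, and put*

$$Y=\int_{\mathcal O}d^\sigma e+\|\Sigma\|_{L^2(\mathcal O)}.$$

*There are $h_0\in(0,1]$ and $C$, depending only on $\mathcal O$ and $N$, such that*

$$Y\le C\Big(\int_{\{d\ge h_0\}}e+\|\Sigma\|_{L^2(\mathcal O)}\Big),\tag{3.7}$$

$$\int_{\{d<h\}}(p+\rho|u|)\le Ch^{1/100}\,Y\qquad(0<h\le h_0).\tag{3.8}$$

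*Proof.* Choose $d_0\le1$ so that $d$ is smooth on $\{d\le2d_0\}$. Put $n=\nabla d$ and $u_n=u\cdot n$.

*Step 1. The normal direction.* Let $\phi\ge0$ be smooth on $(0,\infty)$, with $\phi(t)=t^\sigma$ for $t\le d_0$ and $\phi(t)=0$ for $t\ge2d_0$. Test (1.9) with $(\phi(d)-\tau)_+\,n$ and let $\tau\downarrow0$. The terms containing $\nabla^2d$, and those supported in $\{d\ge d_0\}$, are bounded by $CY$. So is the term containing $\Sigma$, because $d^{\sigma-1}\in L^2$. Thus

$$\int_{\{d<d_0\}}d^{\sigma-1}(p+\rho u_n^2)\le CY.\tag{3.9}$$

For $h\le d_0/4$, put $\mathcal L=\{h\le d<2h\}$ and $\mathcal L^*=\{h/4<d<4h\}$. Then

$$\int_{\mathcal L^*}e\le Ch^{-\sigma}Y,\qquad\int_{\mathcal L^*}(p+\rho u_n^2)\le Ch^{1-\sigma}Y.\tag{3.10}$$

*Step 2. One ball holds little of the energy of the layer.* Cover $\mathcal L$ by at most $Ch^{-2}$ balls $B^i=B_{h/8}(y_i)$, with $y_i\in\mathcal L$, whose doubles $2B^i$ have bounded overlap. Let $\chi$ be a function of $d/h$, supported in $\mathcal L^*$ and equal to $1$ where $h/2\le d\le3h$. Its gradient is parallel to $n$. So (3.1) with $\zeta=\zeta_{h,y_i}$ gives

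$$\frac1h\int_{2B^i}e\le\frac Ch\int_{\mathcal L^*}\big(p+\rho|u||u_n|\big)+Ch^{-1/2}\|\Sigma\|_{L^2}.$$

By (3.10) and the Cauchy–Schwarz inequality,

$$\int_{2B^i}e\le Ch^{1/2-\sigma}Y.\tag{3.11}$$

*Step 3. The velocity is large in few balls.* Put

$$N_i^2=h^{-1}\int_{2B^i}|\nabla u|^2+h^{-3}\int_{2B^i}|u|^2,\qquad A_i=\int_{2B^i}e+h^{3/2}\|\Sigma\|_{L^2(2B^i)}.$$

The trace of $u$ on each level surface of $d$ is bounded in $L^4$, so $\int_{\mathcal L^*}|u|^4\le Ch$. Therefore

$$\sum_iN_i^4\le Ch^{-2}\|\nabla u\|_{L^2}^4+Ch^{-3}\int_{\mathcal L^*}|u|^4\le Ch^{-2}.$$

At most $Ch^{-2/5}$ balls have $N_i^2>h^{-4/5}$. By (3.11), together they contribute at most $Ch^{1/10-\sigma}Y$ to $\int_{\mathcal L}\rho|u|^2$.

On each of the other balls, the rescaled form of (3.4) gives

$$\int_{B^i}\rho|u|^2\le Ch^{-80/199}A_i^{106/199}\Big(\int_{B^i}\rho\Big)^{93/199}.$$

By (3.10), $\sum_iA_i\le Ch^{-\sigma}Y$ and $\sum_i\int_{B^i}\rho\le Ch^{1-\sigma}Y$. Hölder's inequality bounds the contribution of these balls by $Ch^{13/199-\sigma}Y$. Since $13/199>1/16$, we have proved

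$$\int_{\mathcal L}\rho|u|^2\le Ch^{1/16-\sigma}Y.\tag{3.12}$$

*Step 4. Absorption.* Summing (3.10) and (3.12) over dyadic layers gives $\int_{\{d<h\}}d^\sigma e\le Ch^{1/16}Y$. As $Y$ is finite, a small choice of $h_0$ yields (3.7). The same two bounds give

$$\int_{\mathcal L}\rho|u|\le Ch^{(17/16-2\sigma)/2}Y\le Ch^{1/100}Y.$$

Summing once more and using (3.9), we obtain (3.8). ∎

*Proof of Lemma 1.2.* Suppose first that the quadruple is admissible in $B_4$. Apply Proposition 3.2 to the balls $B_t$, $1\le t\le4$. By scaling, $h_0$ and $C$ can be chosen independent of $t$. Then (3.7) gives

$$\int_{B_{t-h_0/2}}e\le C\Big(\int_{B_{t-h_0}}e+\|\Sigma\|_{L^2(B_4)}\Big).$$

Finitely many applications yield

$$\int_{B_3}e\le C(N)\Big(\int_{B_1}e+\|\Sigma\|_{L^2(B_4)}\Big).\tag{3.13}$$

In a general $\mathcal O$, join $B$ to each point of the compact set $\{d\ge h_0\}$ by a chain of small balls, and apply the rescaled (3.13) along the chain. This bounds $\int_{\{d\ge h_0\}}e$ by the right side of (1.10). Now (3.7) and (3.8) finish the proof. ∎

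### 3.3 Estimates at the far field

Define $s\in(1,q)$ by $\frac1s=\frac{29}{30}+\frac1{30q}$.

**Proposition 3.3.** *For each $N$ there are $\delta_0>0$ and $C$ with the following property. Let $(\rho,u,p,\Sigma)$ be admissible in $B_4$, with $\|u\|_{H^1(B_4)}\le N$ and $\delta:=\|\nabla u\|_{L^2(B_4)}\le\delta_0$. Then the quantity $A$ of Proposition 3.1 satisfies*

$$A\le C\big(\langle p\rangle_{B_1}+\|\Sigma\|_{L^2(B_4)}\big),\tag{3.14}$$

*and*

$$\int_{B_1}|p-\langle p\rangle_{B_1}|\le C\big(\delta^{9/10}\langle p\rangle_{B_1}+\|\Sigma\|_{L^2(B_4)}\big).\tag{3.15}$$

*Proof.* Put $v=u-\langle u\rangle_{B_1}$, so that $\|v\|_{H^1(B_2)}\le C\delta$. By (3.2), $\int_{B_1}\rho|v|^2\le CA\delta^2$. Hence

$$\int_{B_1}e\le C\langle p\rangle_{B_1}+CA\delta^2.$$

Insert this in (3.13) and absorb the last term. This gives (3.14).

Next, $\|\rho u\otimes v\|_{L^1(B_1)}\le CA\delta$, while $\|\rho u\otimes v\|_{L^q(B_1)}\le CA$ by (3.3). So $\|\rho u\otimes v\|_{L^s(B_1)}\le CA\delta^{9/10}$. Since $\operatorname{div}(\rho u)=0$, we have $\nabla p=\operatorname{div}(\Sigma-\rho u\otimes v)$, and therefore

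$$p-\langle p\rangle_{B_1}=\mathcal T(\Sigma-\rho u\otimes v).\tag{3.16}$$

Lemma 2.1 ii) gives (3.15). ∎

We return to the solutions $(\rho_\ell,u_\ell)$ of Lemma 1.1. Put

$$p_\ell=1+P_\ell(\rho_\ell)\ge\rho_\ell,\qquad e_\ell=p_\ell+\rho_\ell|u_\ell|^2,\qquad p_\infty=1+\rho_\infty^\gamma.$$

On $\mathbb T_\ell$, let $|x|$ denote the distance to the origin, and write $B^x=B_{|x|/8}(x)$.

**Proposition 3.4.** *There are $R_1$ and numbers $\pi_\ell\to p_\infty$ such that, for all large $\ell$,*

$$\langle|p_\ell-\pi_\ell|\rangle_{B^x}\le C|x|^{-1/4}\qquad(|x|\ge R_1).\tag{3.17}$$

*Moreover, $e_\ell$ is bounded in $L^q_{loc}(\Omega)$, and for small $h$*

$$\int_{\{x\in\Omega:\ \operatorname{dist}(x,K)<h\}}(p_\ell+\rho_\ell|u_\ell|)\le Ch^{1/100}.\tag{3.18}$$

*Proof.* *Step 1. Comparison of distant balls.* Let $|x|\ge R_1$ and $r=|x|/8$. If $R_1$ is large, then $B_{4r}(x)$ avoids $K$ and the supports of $g$ and $\kappa$. In this ball the solution is admissible with $\Sigma(y)=S+\frac13(y-x)\otimes f_\ell$. Rescale the ball to $B_4$. By (1.8),

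$$N\le C,\qquad\delta\le Cr^{-1/2},\qquad\|\Sigma\|_{L^2(B_4)}\le Cr^{-3/2}.$$

For large $R_1$, Proposition 3.3 and $p_\ell\ge1$ give

$$\langle e_\ell\rangle_{B^x}\le C\langle p_\ell\rangle_{B^x},\qquad\big\langle|p_\ell-\langle p_\ell\rangle_{B^x}|\big\rangle_{B^x}\le C|x|^{-1/4}\langle p_\ell\rangle_{B^x}.\tag{3.19}$$

If $|x-x'|\le|x|/16$, the balls $B^x$ and $B^{x'}$ share a fixed fraction of their volumes. So the logarithms of the two means of $p_\ell$ differ by at most $C|x|^{-1/4}$.

Let $x_\ell=(\ell/4,0,0)$ and $\pi_\ell=\langle p_\ell\rangle_{B^{x_\ell}}$. We can pass from $x$ to $x_\ell$ with a bounded number of such steps in each dyadic shell. Summing the geometric series gives

$$\langle|p_\ell-\pi_\ell|\rangle_{B^x}\le C\pi_\ell|x|^{-1/4}.$$

*Step 2. The bound on $\pi_\ell$.* For large $\ell$, we have $p_\ell\ge\pi_\ell/2$ on at least half of $B^{x_\ell}$. Since $\langle\rho_\ell\rangle_{\Omega_\ell}=\rho_\infty$, we also have $\rho_\ell\le C$ on at least three quarters of it. Hence $\pi_\ell\le C$, and (3.17) follows.

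*Step 3. The region near the body.* Fix $R\ge2R_1$ and let $\mathcal O=\Omega\cap B_R$. The solution is admissible in $\mathcal O$ with

$$\Sigma=S+\nabla\Delta^{-1}\big[1_{B_R}(g-\kappa u_\ell+f_\ell)\big],$$

which is bounded in $L^2(\mathcal O)$. By (3.19), $\int_{B^x}e_\ell\le C$ when $|x|=R_1$. Lemma 1.2 now bounds $\int_{\mathcal O}(p_\ell+d^\sigma e_\ell)$. Then (3.3) gives the $L^q_{loc}$ bound, and (3.8) gives (3.18).

*Step 4. The limit of $\pi_\ell$.* Steps 1–3 imply $\langle|p_\ell-\pi_\ell|\rangle_{\Omega_\ell}\le C\ell^{-1/4}$. Define $\varrho_\ell\ge0$ by $1+P_\ell(\varrho_\ell)=\pi_\ell$. Then $|\rho_\ell-\varrho_\ell|^\gamma\le|p_\ell-\pi_\ell|$. Averaging gives $\varrho_\ell\to\rho_\infty$, and hence $\pi_\ell\to p_\infty$. ∎

## 4. Construction of weak solutions

### 4.1 Local compactness

By (1.8) and Proposition 3.4, along a subsequence,

$$\bar u_\ell\to u_\infty,\qquad u_\ell\rightharpoonup u\ \text{ in }H^1_{loc}(\mathbb R^3),\qquad u_\ell\to u\ \text{ a.e.}$$

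Here $\nabla u\in L^2$, $u-u_\infty\in L^6$ and $u=0$ on $K$. In Case II, (1.8) gives $u_\infty=W$.

We may also assume that $(\rho_\ell,\operatorname{div}u_\ell)$ generates a Young measure. We denote its variables by $(\xi,\eta)$, and write $\mathbb E$, $\operatorname{Var}$ and $\operatorname{Cov}$ for the pointwise mean, variance and covariance. Put

$$\rho=\mathbb E\xi,\qquad\overline P=\mathbb E\xi^\gamma,\qquad\mathcal D=\mathbb E\eta^2\in L^1(\mathbb R^3).$$

The term $\ell^{-1}\rho_\ell^\alpha$ tends to zero in measure and is locally equi-integrable, so it disappears in the limit. Thus $\rho_\ell\rightharpoonup\rho$ and $P_\ell(\rho_\ell)\rightharpoonup\overline P$ in $L^q_{loc}(\Omega)$. Egorov's theorem and the $L^q_{loc}$ bound identify the weak limits of $\rho_\ell u_\ell$ and $\rho_\ell u_\ell\otimes u_\ell$ as $\rho u$ and $\rho u\otimes u$.

By (3.18), the convergence of $\rho_\ell u_\ell$ and of the pressure holds weakly in $L^1_{loc}(\mathbb R^3)$. So $\operatorname{div}(\rho u)=0$ in $\mathcal D'(\mathbb R^3)$, and the momentum equation holds with $\overline P$ in place of $P$. Finally, (1.4) passes to the limit as

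$$\operatorname{div}\big(\mathbb E[b(\xi)]\,u\big)+\mathbb E\big[(\xi b'(\xi)-b(\xi))\eta\big]=0\quad\text{in }\mathcal D'(\mathbb R^3).\tag{4.1}$$

The next statement is the effective viscous flux identity of Lions [13].

**Lemma 4.1.** *For every bounded continuous $b$, almost everywhere,*

$$\operatorname{Cov}(\xi^\gamma,b(\xi))=\nu\operatorname{Cov}(\eta,b(\xi)).\tag{4.2}$$

*Consequently,*

$$\operatorname{Var}\xi^\gamma\le\nu^2\mathcal D,\qquad\operatorname{Var}\xi\le1+\nu^2\mathcal D.\tag{4.3}$$

*Proof.* On $K$ all these quantities vanish. Fix $\psi\in C_c^\infty(\Omega)$ and put

$$\varphi_\ell=\nabla\Delta^{-1}\big[\psi\,(b(\rho_\ell)-\mathbb Eb)\big].$$

These fields are bounded in $W^{1,t}_{loc}$ for every $t<\infty$, and they tend to zero locally uniformly. Test (1.6) with $\psi\varphi_\ell$. Since $\operatorname{curl}\varphi_\ell=0$, we obtain

$$\int\psi^2\big(P_\ell(\rho_\ell)-\nu\operatorname{div}u_\ell\big)\big(b(\rho_\ell)-\mathbb Eb\big)=-\int\psi\,(\rho_\ell u_\ell\cdot\nabla\varphi_\ell)\cdot u_\ell+o(1).$$

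Let $\tilde u$ be a mollification of the truncation of $u$ at a high level $\Lambda$. By the $L^q_{loc}$ bound on $e_\ell$, we can make

$$\limsup_\ell\big\|\rho_\ell|u_\ell||u_\ell-\tilde u|\big\|_{L^s(\operatorname{supp}\psi)}$$

as small as we like. Indeed, the set $\{|u_\ell|>\Lambda\}$ has small measure, and off it we use bounded convergence. We may therefore replace the last factor $u_\ell$ by $\tilde u$. The continuity equation then gives

$$\int\psi\,(\rho_\ell u_\ell\cdot\nabla\varphi_\ell)\cdot\tilde u=-\int\big(\rho_\ell u_\ell\cdot\nabla(\psi\tilde u)\big)\cdot\varphi_\ell\to0.$$

This proves (4.2).

For $b=\min(\xi^\gamma,k)$ we find

$$\operatorname{Var}b\le\operatorname{Cov}(\xi^\gamma,b)\le\nu\mathcal D^{1/2}(\operatorname{Var}b)^{1/2}.$$

Letting $k\to\infty$ gives the first bound in (4.3). The second follows from $|\xi-c|^\gamma\le|\xi^\gamma-c^\gamma|$ with $c=\overline P^{1/\gamma}$. ∎

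We next recover the renormalized equation, following the method of Feireisl [6]. Let $T$ be smooth, concave and nondecreasing, with $T(\xi)=\xi$ on $[0,1]$ and $T=2$ on $[3,\infty)$. For $k>0$ put $T_k(\xi)=kT(\xi/k)$.

**Lemma 4.2.** *The pair $(\rho,u)$ satisfies (1.4) in $\mathcal D'(\mathbb R^3)$.*

*Proof.* Put $f_k=\mathbb ET_k(\xi)$ and $\tau_k=T_k-\xi T_k'$, so that $0\le\tau_k\le2k1_{\{\xi>k\}}$. By (4.1) and Lemma 2.1 iii),

$$\operatorname{div}(b(f_k)u)+\big(f_kb'(f_k)-b(f_k)\big)\operatorname{div}u=b'(f_k)\,\mathbb E[\tau_k\eta].$$

Suppose that $b'=0$ on $[M,\infty)$ and that $k\ge2M$. Where $f_k\le M$, we have $\tau_k\le4|T_k(\xi)-f_k|$. By (4.3), the right side is then at most $C(\operatorname{Var}\xi)^{1/2}\mathcal D^{1/2}\le C(1+\mathcal D)$. It tends to zero almost everywhere, because $\mathbb E\xi^2<\infty$. Since $f_k\to\rho$, dominated convergence gives (1.4). ∎

### 4.2 The limit at infinity

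**Proposition 4.1.** *We have $\int_{B_1(x)}|\overline P-\rho_\infty^\gamma|\to0$ as $|x|\to\infty$. Moreover, the set $Z=\{\overline P<\rho_\infty^\gamma/2\}$ satisfies*

$$|Z\cap B_R|\le CR^{9/10}\qquad(R\ge1).\tag{4.4}$$

*Proof.* *Step 1. From large balls to unit balls.* Put $p=1+\overline P$. The quadruple $(\rho,u,p,S)$ is admissible in every ball lying far enough from the origin. By (3.17) and weak lower semicontinuity, $\langle|p-p_\infty|\rangle_{B^x}\le C|x|^{-1/4}$.

Let $\omega(x)=\|\nabla u\|_{L^2(\{|y|>|x|/2\})}$, which tends to zero as $|x|\to\infty$. For large $|x|$ and $1\le r\le|x|/8$, Proposition 3.3 applies to the rescaled ball $B_{4r}(x)$, with $\delta\le r^{-1/2}\omega(x)$. It gives

$$\big\langle|p-\langle p\rangle_{B_r(x)}|\big\rangle_{B_r(x)}\le C\big(r^{-1/2}\omega(x)\big)^{9/10}\langle p\rangle_{B_r(x)}.$$

Summing over dyadic radii, we obtain

$$\langle|p-p_\infty|\rangle_{B_1(x)}\le C\big(\omega(x)^{9/10}+|x|^{-1/4}\big)\to0.$$

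*Step 2. The set $Z$ in one unit ball.* Let $B=B_1(x)$, with $|x|$ so large that $|\langle p\rangle_B-p_\infty|\le\rho_\infty^\gamma/4$ and $\delta=\|\nabla u\|_{L^2(B_4(x))}\le\min(\delta_0,1)$. Then $A\le C$ by (3.14). Put $v=u-\langle u\rangle_B$, and split the tensor in (3.16) as $G_1-G_2$, where

$$G_1=S-1_{\{p\le2p_\infty\}}\,\rho u\otimes v,\qquad G_2=1_{\{p>2p_\infty\}}\,\rho u\otimes v.$$

Sobolev's inequality gives $\|G_1\|_{L^2(B)}\le C\delta$. By (3.15),

$$\int_{B\cap\{p>2p_\infty\}}p\le C\int_B|p-\langle p\rangle_B|\le C\delta^{9/10}.$$

Together with $\int_B\rho|v|^2\le C\delta^2$, this yields

$$\|G_2\|_{L^1(B)}\le C\delta\cdot\delta^{9/20}+C\delta^2\le C\delta^{29/20}.$$

Interpolation with $\|G_2\|_{L^q(B)}\le C$ gives $\|G_2\|_{L^s(B)}\le C\delta^{7/5}$. On $Z\cap B$ we have $|p-\langle p\rangle_B|\ge\rho_\infty^\gamma/4$. So, by (3.16) and Chebyshev's inequality,

$$|Z\cap B|\le C\|\mathcal TG_1\|_{L^2}^2+C\|\mathcal TG_2\|_{L^s}\le C\delta^{7/5}.$$

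*Step 3. Summation.* Outside a fixed bounded set, cover $B_R$ by $CR^3$ such balls whose enlargements have bounded overlap. Since $\sum\delta^2\le C$, Hölder's inequality gives $\sum\delta^{7/5}\le C(R^3)^{3/10}$. This is (4.4). ∎

### 4.3 Global compactness: the proof of Theorems 1.1 and 1.2

**Proposition 4.2.** *Almost everywhere $\operatorname{Cov}(\xi^\gamma,\xi)=0$. Hence $\rho_\ell\to\rho$ locally in measure and $\overline P=\rho^\gamma$.*

*Proof.* *Step 1. The size of the defect.* Let $\Psi=\mathbb E[\xi\log\xi]-\rho\log\rho\ge0$, and define $c$ by $c^\gamma=\max(\overline P,\rho_\infty^\gamma/2)$. Then

$$\Psi\le\mathbb E\big[\xi\log(\xi/c)-\xi+c\big]\le C\,\mathbb E\min\big(|\xi-c|^2,|\xi-c|^{3/2}\big).$$

Since $c$ is bounded below, $|\xi-c|\le C|\xi^\gamma-c^\gamma|$. By (4.3), $\mathbb E|\xi^\gamma-c^\gamma|^2\le C(\mathcal D+1_Z)$. It follows that

$$\Psi+\Psi^{6/5}\le C(\mathcal D+1_Z).$$

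Using (4.4) and $u-u_\infty\in L^6$, we obtain, for $R\ge1$,

$$\int_{B_{2R}}\Psi|u|\le C\big(R^{9/10}+R^{3/4}\big).\tag{4.5}$$

*Step 2. The equation for the defect.* For $k\ge2$, put

$$\theta_k=T_k-T_{1/k},\qquad L_k(\xi)=\xi\int_0^\xi\theta_k(t)\,t^{-2}dt.$$

The function $\theta_k$ vanishes near $0$ and is constant for large $\xi$. It satisfies $0\le\theta_k'\le1$, and $\theta_k(\xi)\to\xi$ as $k\to\infty$. Therefore $L_k$ is a linear function plus a renormalizing function, with

$$\xi L_k'-L_k=\theta_k,\qquad0\le L_k''\le1/\xi.$$

In particular, $\Psi_k=\mathbb EL_k(\xi)-L_k(\rho)$ satisfies $0\le\Psi_k\le\Psi$. Subtract (1.4), given by Lemma 4.2, from (4.1), and use (4.2). The result is

$$\operatorname{div}(\Psi_ku)+\frac1\nu\operatorname{Cov}(\xi^\gamma,\theta_k(\xi))=\big(\theta_k(\rho)-\mathbb E\theta_k(\xi)\big)\operatorname{div}u\quad\text{in }\mathcal D'(\mathbb R^3).\tag{4.6}$$

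*Step 3. Conclusion.* The right side of (4.6) is bounded by $(\operatorname{Var}\xi)^{1/2}|\operatorname{div}u|\le C(1+\mathcal D)$, and it tends to zero almost everywhere as $k\to\infty$. The covariance on the left is nonnegative.

Test (4.6) with a cut-off function that equals $1$ on $B_R$, is supported in $B_{2R}$, and has gradient at most $2/R$. Let $k\to\infty$. Fatou's lemma and (4.5) give

$$\int_{B_R}\operatorname{Cov}(\xi^\gamma,\xi)\le\frac CR\int_{B_{2R}}\Psi|u|\le CR^{-1/10}.$$

Letting $R\to\infty$ shows that the covariance vanishes. So the law of $\xi$ is a Dirac mass almost everywhere. ∎

By Section 4.1 and Propositions 4.1 and 4.2, the pair $(\rho,u)$ is a weak solution in the sense of Definition 1.1, in both cases.

*Proof of Theorem 1.2.* Take Case II with $W$ equal to the prescribed velocity. We saw that $\bar u_\ell\to W$. Inequality (1.12) follows from (1.7) by weak lower semicontinuity, since $g$ and $\kappa$ have compact support. ∎

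*Proof of Theorem 1.1.* Take Case I. As $\bar u_\ell\to u_\infty$, inequality (1.11) follows from (1.7).

Let $\chi$ be as in (1.5), and test (1.6) with $1-\chi$ times the $j$-th coordinate vector. This gives

$$\int\big(\rho_\ell u_{\ell,i}u_{\ell,j}+P_\ell(\rho_\ell)\delta_{ij}-S_{\ell,ij}\big)\,\partial_i\chi=F_j\,\ell^{-3}\int_{\mathbb T_\ell}(1-\chi).$$

The gradient of $\chi$ has compact support in $\Omega$. So the left side tends to $\mathcal F_j$, while the right side tends to $F_j$. Hence $\mathcal F=F$.

Finally, suppose that $F\cdot u_\infty\le0$. Then (1.11) forces $u$ to be constant, and so $u=0$, because it vanishes on $K$. The pressure is then constant in $\Omega$, and (1.5) gives $F=\mathcal F=0$. ∎
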